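\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rmq}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Gr{{\rm{Gr}}}
\def\PP{{\mathcal{P}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\e{{\mathbf{e}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}

\title{Strings, Cluster Variables and the Uniqueness of Markov Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Markov numbers are the Euler characteristics of the total Grassmannians of the string modules which give the cluster variables of the once-punctured torus. There are about $0.18(\log x)^2$ Markov triples with entries at most $x$. We prove that all but $O((\log\log x)^{72})$ of them are determined by their largest entry, as predicted by the uniqueness conjecture of Frobenius.
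\end{abstract}

\maketitle

\section*{Introduction}

A \emph{Markov triple} is an unordered triple of positive integers satisfying
$$a^2+b^2+c^2=3abc,$$
and its entries are called \emph{Markov numbers}. These numbers first arose in Diophantine approximation, and they have since appeared in hyperbolic geometry, in algebraic geometry and in the theory of cluster algebras. In 1913, Frobenius asked whether a Markov triple is determined by its largest entry \cite{Frobenius}. The affirmative statement is known as the \emph{uniqueness conjecture}, see \cite{Aigner}.

In \cite{ADSS}, Assem, Dupont, Schiffler and Smith expressed the cluster character of a string module $M$ as a product of $2\times 2$ matrices. Setting all variables equal to $1$, they computed the Euler characteristic $\chi(\Gr(M))$ of the total Grassmannian of $M$ by a product in $SL(2,\Z)$. One may then ask how much of the module this integer remembers. For the cluster variables of the once-punctured torus, the integers in question are the Markov numbers \cite{Propp,BBH}, and the question is exactly the uniqueness conjecture. Formulae of this kind, in the language of snake graphs and continued fractions \cite{CS}, have led to proofs of Aigner's conjectures on the ordering of Markov numbers \cite{RS,LLRS}, see also \cite{Gaster}.

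Uniqueness is known under arithmetic assumptions on the largest entry $c$, for instance when $c$ or one of $3c\pm 2$ is a prime power \cite{Baragar,Button,Schmutz,Zhang}. However, almost all Markov numbers are composite \cite{BGS}. Zagier proved that the number of Markov triples with entries at most $x$ is asymptotic to $C(\log x)^2$, with $C=0.1807\ldots$ \cite{Zagier}. The number of triples with a given largest entry $c$ is $O((\log\log 3c)^2)$, see \cite{DLN}. As far as we know, it had not been shown that the conjecture holds for a positive proportion of Markov triples.

Our main result (Theorem \ref{theorem:main} below) shows that it holds outside an extremely thin set. If $E(x)$ is the number of pairs of distinct Markov triples having the same largest entry, this entry being at most $x$, then
$$E(x)=O\left((\log\log x)^{72}\right).$$
In particular, the conjecture holds for a set of Markov numbers of density one, and Zagier's formula counts distinct Markov numbers unconditionally. We do not prove the full conjecture. The proof shows that counterexamples are incompatible with one another, and it cannot exclude an isolated one.

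Our first tool is the convex norm attached to Markov numbers by Fock \cite{Fock} and by McShane and Rivin \cite{MR}. It has a corner in each rational direction, and the size of this corner is about the inverse square of the corresponding Markov number. The norm is thus very close to a piecewise linear function with few pieces. A determinant argument in the spirit of \cite{BP} then forces counterexamples to satisfy linear relations. If many of them satisfy the same relations, corners in two different places must cancel. We rule this out using the integrality of Markov numbers and our second tool, the theory of linear forms in logarithms.

The paper is organised as follows. Section \ref{section:formula} gives a formula for the norm, and Section \ref{section:collisions} introduces collisions and recalls the Diophantine background. Sections \ref{section:ladders} and \ref{section:planes} treat two special families of collisions, to which the general case is reduced in Section \ref{section:main}. Section \ref{section:applications} contains applications, and the last section contains examples.

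\section{The norm formula}\label{section:formula}

\subsection{Notations}
Let $\PP$ be the set of primitive integer vectors in the quadrant $\R_{\geq 0}^2$, and let $\e_1=(1,0)$ and $\e_2=(0,1)$. We denote by $|v|$ the $\ell^1$-norm of $v$, and we set $[v,w]=\det(v,w)$ and $[v,w]_+=\max([v,w],0)$. For non-zero vectors in the quadrant, we write $v<w$ if $[v,w]>0$. The \emph{interval} between $v$ and $w$ is the open cone $(v,w)=(w,v)$ which they span. Two elements $v,w$ of $\PP$ are \emph{neighbours} if $[v,w]=\pm1$.

We recall the standard properties of the Stern--Brocot tree. The elements of $\PP\setminus\{\e_1,\e_2\}$ are called \emph{nodes}. Each node $\nu$ is, in a unique way, the sum of two neighbours $\nu^-<\nu^+$, its \emph{parents}. We set $I(\nu)=(\nu^-,\nu^+)$. A node $\mu\neq\nu$ in $I(\nu)$ is said to be \emph{below} $\nu$, and the two nodes are then called \emph{nested}. In this case $\mu=a\nu+b\nu^{\pm}$ with integers $a,b\geq1$, and $I(\mu)\subset(\nu,\nu^{\pm})$. Two distinct nodes which are not nested lie below, and on opposite sides of, a unique node, their \emph{common ancestor}. Finally, if $v\neq w$ are in $\PP$, then $(v,w)$ contains a unique node $\nu$ such that $(v,w)\subset I(\nu)$. We call it the \emph{apex} of $(v,w)$. It satisfies $|\nu|\leq|v|+|w|$.

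\subsection{Markov numbers}
Set $m(\e_1)=1$ and $m(\e_2)=2$. For a node $\nu$, let $m(\nu)$ be the larger of the two numbers which complete $m(\nu^-),m(\nu^+)$ to a Markov triple. By Markov's theorem \cite[Chapter 3]{Aigner}, this gives a bijection from the nodes to the Markov triples other than $(1,1,1)$ and $(1,1,2)$, and these triples have distinct entries. The uniqueness conjecture thus says that $m$ is injective on $\PP$. The bijection also gives the following.

\begin{lem}\label{lem:pairs}
Let $u,v$ be neighbours and let $u',v'$ be neighbours. If $m(u)=m(u')$ and $m(v)=m(v')$, then $u=u'$ and $v=v'$. \hfill\qed
\end{lem}

For $v\in\PP$, we define $t(v)$, $N(v)>0$ and $\kappa(v)$ by
$$t(v)=3m(v)=2\cosh N(v),\qquad \kappa(v)=\log\frac{t(v)^2}{t(v)^2-4}.$$
Since $\kappa(v)=2\log\coth N(v)$, we have
\begin{equation}\label{eq:kappa}
4e^{-2N(v)}\leq\kappa(v)=4e^{-2N(v)}\left(1+O(e^{-2N(v)})\right).
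\end{equation}
Since distinct values of $t$ differ by at least $3$, we have
\begin{equation}\label{eq:gap}
|N(v)-N(w)|<e^{-N(v)}\ \Longrightarrow\ m(v)=m(w).
\end{equation}
The first point of the next lemma is the almost-additivity used by Zagier \cite{Zagier}.

\begin{lem}\label{lem:growth}
Let $\nu$ be a node and let $v\in\PP$.
\begin{enumerate}[a)]
\item The number $\delta(\nu)=N(\nu^-)+N(\nu^+)-N(\nu)$ satisfies $0<\delta(\nu)\leq 9/t(\nu)^2$.
\item We have $|v|/3\leq N(v)\leq 2|v|$.
\item If $\mu$ is below $\nu$, then $N(\mu)\geq N(\nu)+\min N(\nu^\pm)-\frac12\geq N(\nu)+\frac25$.
\item For $R\geq1$, there are $O(R^2)$ nodes $\mu\in I(\nu)$ with $N(\mu)\leq N(\nu)+R$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $t_\pm=t(\nu^\pm)$ and $t=t(\nu)\geq15$. The polynomial $y^2-t_-t_+y+t_-^2+t_+^2$ has roots $t$ and $t_0$, with $t_0\leq\max t_\pm\leq t/2$. It takes the value $4$ at $s=2\cosh(N(\nu^-)+N(\nu^+))$, and $s>t_-t_+/2$. Hence $(s-t)(s-t_0)=4$ and $0<s-t\leq 8/t$. This gives a), because $\delta(\nu)\leq(s-t)/\sqrt{t^2-4}$.

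As $\delta(\nu)<\frac12$, induction shows that, for neighbours $u,u'$ and coprime $a,b\geq0$,
$$N(au+bu')-\tfrac12\geq a\left(N(u)-\tfrac12\right)+b\left(N(u')-\tfrac12\right).$$
The other points follow from this inequality, from a), and from the values $N(\e_1)=0.96\ldots$ and $N(\e_2)=1.76\ldots$
\end{proof}

In particular, the minimum of $N$ on $\PP\cap(v,w)$ is attained at the apex. We call it the \emph{depth} of the interval and denote it by $d(v,w)$. By b) and \eqref{eq:kappa}, for $d\geq0$,
\begin{equation}\label{eq:tail}
\sum_{N(\mu)\geq d}\kappa(\mu)|\mu|=O\left((1+d)^3e^{-2d}\right).
\end{equation}

\subsection{Chains}\label{ssection:chains}
Fix $u\in\PP$ and a side of $u$ in the quadrant. The neighbours of $u$ on this side form a \emph{chain} $u^*+ku$, with $k\geq0$. Here $u^*$ is a parent of $u$ if $u$ is a node, and $\{u,u^*\}=\{\e_1,\e_2\}$ otherwise. Write $t=t(u)$ and $\eps=e^{N(u)}$. Then $\eps$ is a unit of norm $1$ in a real quadratic field, whose conjugation is denoted by a bar.

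The numbers $t_k=t(u^*+ku)$ satisfy $t_{k+1}+t_{k-1}=t\,t_k$ and $t^2+t_k^2+t_{k+1}^2=t\,t_kt_{k+1}$. Therefore
\begin{equation}\label{eq:beta}
t_k=\beta\eps^k+\bar\beta\eps^{-k},\qquad\beta=\frac{t_1-t_0\eps^{-1}}{\eps-\eps^{-1}}>0,\qquad\beta\bar\beta=\frac{t^2}{t^2-4}.
\end{equation}

\subsection{A formula for the norm}
The convexity in the following statement is due to \cite{Fock,MR}, and closely related formulae for the corners appear in \cite{Hines,Gaster}. We include a proof of the form that we need.

\begin{prop}\label{prop:formula}
There is a linear form $\alpha_0$ such that, for every $v\in\PP$,
\begin{equation}\label{eq:formula}
N(v)=\alpha_0(v)+\sum_{\mu\textrm{ node}}\kappa(\mu)\,[\mu,v]_+.
\end{equation}
For a chain as above, let $\alpha$ be the linear form with $\alpha(u)=\log\eps$ and $\alpha(u^*)=\log\beta$. Then, for $v$ on the chosen side of $u$,
\begin{equation}\label{eq:tangent}
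N(v)-\alpha(v)=\sum_{\mu\in\PP\cap(u,v)}\kappa(\mu)\,|[\mu,v]|.
\end{equation}
\end{prop}
\begin{proof}
The function $\varphi_\nu(v)=[\nu^-,v]_+-[\nu,v]_++[\nu^+,v]_+$ vanishes outside $I(\nu)$, and equals $\min(a,b)$ at $a\nu^-+b\nu^+\in I(\nu)$. Subtracting $\delta(\nu)\varphi_\nu$ turns the linear interpolation of $N$ on $I(\nu)$ into its interpolations on $(\nu^-,\nu)$ and $(\nu,\nu^+)$. Hence $N+\sum_\nu\delta(\nu)\varphi_\nu$ is linear on $\PP$. Since $\sum\delta(\nu)|\nu|^2$ converges, we may rearrange the terms. We get \eqref{eq:formula} with some coefficients $c(\mu)$ in place of $\kappa(\mu)$, such that $\sum|c(\mu)||\mu|^2$ converges.

It follows that \eqref{eq:tangent} holds with the coefficients $c(\mu)$, for some linear form $\alpha$ with $\alpha(u)=N(u)$. If $v=u^*+ku$, every node $\mu\in(u,v)$ has $|\mu|>|v|$, so the right-hand side tends to $0$ as $k\to\infty$. By \eqref{eq:beta}, we get $\alpha(u^*)=\log\beta$.

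Let now $u$ be a node, and let $\alpha_\pm,\beta_\pm$ correspond to its two sides. Then $\alpha_+-\alpha_-=c(u)[u,\cdot\,]$. Evaluating at $u^+=u-u^-$ gives $c(u)=\log(\beta_+\beta_-/\eps)$. When the recurrence for $t(u^\pm+ku)$ is continued to $k=-1$, it takes the value $t(u^\mp)$. Thus $\beta_-=\bar\beta_+\eps$, and $c(u)=\kappa(u)$ by \eqref{eq:beta}.
\end{proof}

We use \eqref{eq:formula} to extend $N$ to the whole quadrant. The extension is positively homogeneous, and it is strictly convex on every line which avoids the origin.

\section{Collisions}\label{section:collisions}

\subsection{Definitions}
From now on, $L$ is a sufficiently large real number, and
$$\Lambda=\log L,\qquad T=\Lambda^5.$$

\begin{defi}
A \emph{collision} is a pair $(v,w)$ of distinct elements of $\PP$ such that $N(v)=N(w)\leq L$.
\end{defi}

We write $A\ll B$ for $A=O(B)$, and $A\lesssim B$ for $|A|\leq L^{O(1)}B$. A real number $A$ is \emph{small} if $A\lesssim e^{-T}$. A rational number is \emph{short} if its numerator and denominator are $\lesssim 1$. Thus a number which is both short and small is zero. In each statement, the implied constants depend only on those in the hypotheses, so that in the end they are all absolute.

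By \eqref{eq:tail} and \eqref{e q:dummy}\iffalse\fi
\end{document}The source above broke off in Section 2. The complete paper follows and replaces it.

\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Gr{{\rm{Gr}}}
\def\PP{{\mathcal{P}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\e{{\mathbf{e}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}

\title{Strings, Cluster Variables and the Uniqueness of Markov Numbers}

\begin{document}

\begin{abstract}
The Markov numbers are the Euler characteristics of the total Grassmannians of the string modules which give the cluster variables of the once-punctured torus. There are about $0.18(\log x)^2$ Markov triples with entries at most $x$. We prove that all but $O((\log\log x)^{72})$ of them are determined by their largest entry, as predicted by the uniqueness conjecture of Frobenius.
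\end{abstract}

\maketitle

\section*{Introduction}

A \emph{Markov triple} is an unordered triple of positive integers satisfying
$$a^2+b^2+c^2=3abc,$$
and its entries are called \emph{Markov numbers}. These numbers first arose in Diophantine approximation, and they have since appeared in hyperbolic geometry, in algebraic geometry and in the theory of cluster algebras. In 1913, Frobenius asked whether a Markov triple is determined by its largest entry \cite{Frobenius}. The affirmative statement is known as the \emph{uniqueness conjecture}, see \cite{Aigner}.

In \cite{ADSS}, Assem, Dupont, Schiffler and Smith expressed the cluster character of a string module $M$ as a product of $2\times 2$ matrices. Setting all variables equal to $1$, they computed the Euler characteristic $\chi(\Gr(M))$ of the total Grassmannian of $M$ by a product in $SL(2,\Z)$. One may then ask how much of the module this integer remembers. For the cluster variables of the once-punctured torus, the integers in question are the Markov numbers \cite{Propp,BBH}, and the question is exactly the uniqueness conjecture. Formulae of this kind, in the language of snake graphs and continued fractions \cite{CS}, have led to proofs of Aigner's conjectures on the ordering of Markov numbers \cite{RS,LLRS}, see also \cite{Gaster}.

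Uniqueness is known under arithmetic assumptions on the largest entry $c$, for instance when $c$ or one of $3c\pm 2$ is a prime power \cite{Baragar,Button,Schmutz,Zhang}. However, almost all Markov numbers are composite \cite{BGS}. Zagier proved that the number of Markov triples with entries at most $x$ is asymptotic to $C(\log x)^2$, with $C=0.1807\ldots$ \cite{Zagier}. The number of triples with a given largest entry $c$ is $O((\log\log 3c)^2)$, see \cite{DLN}. As far as we know, it had not been shown that the conjecture holds for a positive proportion of Markov triples.

Our main result (Theorem \ref{theorem:main} below) shows that it holds outside an extremely thin set. If $E(x)$ is the number of pairs of distinct Markov triples having the same largest entry, this entry being at most $x$, then
$$E(x)=O\left((\log\log x)^{72}\right).$$
In particular, the conjecture holds for a set of Markov numbers of density one, and Zagier's formula counts distinct Markov numbers unconditionally. We do not prove the full conjecture. The proof shows that many counterexamples cannot coexist, and it does not exclude an isolated one.

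Our first tool is the convex norm attached to Markov numbers by Fock \cite{Fock} and by McShane and Rivin \cite{MR}. It has a corner in each rational direction, and the size of this corner is about the inverse square of the corresponding Markov number. The norm is thus very close to a piecewise linear function with few pieces. A determinant argument in the spirit of \cite{BP} then forces counterexamples to satisfy linear relations. If many of them satisfy the same relations, corners in two different places must cancel. We rule this out using the integrality of Markov numbers and our second tool, the theory of linear forms in logarithms.

The paper is organised as follows. Section \ref{section:formula} gives a formula for the norm, and Section \ref{section:collisions} introduces collisions and recalls the Diophantine background. Sections \ref{section:ladders} and \ref{section:planes} treat two special families of collisions, to which the general case is reduced in Section \ref{section:main}. Section \ref{section:applications} contains applications, and the last section contains examples.

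\section{The norm formula}\label{section:formula}

\subsection{Notations}
Let $\PP$ be the set of primitive integer vectors in the quadrant $\R_{\geq 0}^2$, and let $\e_1=(1,0)$ and $\e_2=(0,1)$. We denote by $|v|$ the $\ell^1$-norm of $v$, and we set $[v,w]=\det(v,w)$ and $[v,w]_+=\max([v,w],0)$. For non-zero vectors in the quadrant, we write $v<w$ if $[v,w]>0$. The \emph{interval} between $v$ and $w$ is the open cone $(v,w)=(w,v)$ which they span. Two elements $v,w$ of $\PP$ are \emph{neighbours} if $[v,w]=\pm1$.

We recall the standard properties of the Stern--Brocot tree. The elements of $\PP\setminus\{\e_1,\e_2\}$ are called \emph{nodes}. Each node $\nu$ is, in a unique way, the sum of two neighbours $\nu^-<\nu^+$, its \emph{parents}. We set $I(\nu)=(\nu^-,\nu^+)$. A node $\mu\neq\nu$ in $I(\nu)$ is said to be \emph{below} $\nu$, and the two nodes are then called \emph{nested}. In this case $\mu=a\nu+b\nu^{\pm}$ with integers $a,b\geq1$, and $I(\mu)\subset(\nu,\nu^{\pm})$. Two distinct nodes which are not nested lie below, and on opposite sides of, a unique node, their \emph{common ancestor}. Finally, if $v\neq w$ are in $\PP$, then $(v,w)$ contains a unique node $\nu$ such that $(v,w)\subset I(\nu)$. We call it the \emph{apex} of $(v,w)$. It satisfies $|\nu|\leq|v|+|w|$.

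\subsection{Markov numbers}
Set $m(\e_1)=1$ and $m(\e_2)=2$. For a node $\nu$, let $m(\nu)$ be the larger of the two numbers which complete $m(\nu^-),m(\nu^+)$ to a Markov triple. By Markov's theorem \cite[Chapter 3]{Aigner}, this gives a bijection from the nodes to the Markov triples other than $(1,1,1)$ and $(1,1,2)$, and these triples have distinct entries. The uniqueness conjecture thus says that $m$ is injective on $\PP$. The bijection also gives the following.

\begin{lem}\label{lem:pairs}
Let $u,v$ be neighbours and let $u',v'$ be neighbours. If $m(u)=m(u')$ and $m(v)=m(v')$, then $u=u'$ and $v=v'$. \hfill\qed
\end{lem}

For $v\in\PP$, we define $t(v)$, $N(v)>0$ and $\kappa(v)$ by
$$t(v)=3m(v)=2\cosh N(v),\qquad \kappa(v)=\log\frac{t(v)^2}{t(v)^2-4}.$$
Since $\kappa(v)=2\log\coth N(v)$, we have
\begin{equation}\label{eq:kappa}
4e^{-2N(v)}\leq\kappa(v)=4e^{-2N(v)}\left(1+O(e^{-2N(v)})\right).
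\end{equation}
Since distinct values of $t$ differ by at least $3$, we have
\begin{equation}\label{eq:gap}
|N(v)-N(w)|<e^{-N(v)}\ \Longrightarrow\ m(v)=m(w).
\end{equation}
The first point of the next lemma is the almost-additivity used by Zagier \cite{Zagier}.

\begin{lem}\label{lem:growth}
Let $\nu$ be a node and let $v\in\PP$.
\begin{enumerate}[a)]
\item The number $\delta(\nu)=N(\nu^-)+N(\nu^+)-N(\nu)$ satisfies $0<\delta(\nu)\leq 9/t(\nu)^2$.
\item We have $|v|/3\leq N(v)\leq 2|v|$.
\item If $\mu$ is below $\nu$, then $N(\mu)\geq N(\nu)+\min N(\nu^\pm)-\frac12\geq N(\nu)+\frac25$.
\item For $R\geq1$, there are $O(R^2)$ nodes $\mu\in I(\nu)$ with $N(\mu)\leq N(\nu)+R$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $t_\pm=t(\nu^\pm)$ and $t=t(\nu)\geq15$. The polynomial $y^2-t_-t_+y+t_-^2+t_+^2$ has roots $t$ and $t_0$, with $t_0\leq\max t_\pm\leq t/2$. It takes the value $4$ at $s=2\cosh(N(\nu^-)+N(\nu^+))$, and $s>t_-t_+/2$. Hence $(s-t)(s-t_0)=4$ and $0<s-t\leq 8/t$. This gives a), because $\delta(\nu)\leq(s-t)/\sqrt{t^2-4}$.

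As $\delta(\nu)<\frac12$, induction shows that, for neighbours $u,u'$ and coprime $a,b\geq0$,
$$N(au+bu')-\tfrac12\geq a\left(N(u)-\tfrac12\right)+b\left(N(u')-\tfrac12\right).$$
The other points follow from this inequality, from a), and from the values $N(\e_1)=0.96\ldots$ and $N(\e_2)=1.76\ldots$
\end{proof}

In particular, the minimum of $N$ on $\PP\cap(v,w)$ is attained at the apex. We call it the \emph{depth} of the interval and denote it by $d(v,w)$. By b) and \eqref{eq:kappa}, for $d\geq0$,
\begin{equation}\label{eq:tail}
\sum_{N(\mu)\geq d}\kappa(\mu)|\mu|=O\left((1+d)^3e^{-2d}\right).
\end{equation}

\subsection{Chains}\label{ssection:chains}
Fix $u\in\PP$ and a side of $u$ in the quadrant. The neighbours of $u$ on this side form a \emph{chain} $u^*+ku$, with $k\geq0$. Here $u^*$ is a parent of $u$ if $u$ is a node, and $\{u,u^*\}=\{\e_1,\e_2\}$ otherwise. Write $t=t(u)$ and $\eps=e^{N(u)}$. Then $\eps$ is a unit of norm $1$ in a real quadratic field, whose conjugation is denoted by a bar.

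The numbers $t_k=t(u^*+ku)$ satisfy $t_{k+1}+t_{k-1}=t\,t_k$ and $t^2+t_k^2+t_{k+1}^2=t\,t_kt_{k+1}$. Therefore
\begin{equation}\label{eq:beta}
t_k=\beta\eps^k+\bar\beta\eps^{-k},\qquad\beta=\frac{t_1-t_0\eps^{-1}}{\eps-\eps^{-1}}>0,\qquad\beta\bar\beta=\frac{t^2}{t^2-4}.
\end{equation}

\subsection{A formula for the norm}
The convexity in the following statement is due to \cite{Fock,MR}, and closely related formulae for the corners appear in \cite{Hines,Gaster}. We include a proof of the form that we need.

\begin{prop}\label{prop:formula}
There is a linear form $\alpha_0$ such that, for every $v\in\PP$,
\begin{equation}\label{eq:formula}
N(v)=\alpha_0(v)+\sum_{\mu\textrm{ node}}\kappa(\mu)\,[\mu,v]_+.
\end{equation}
For a chain as above, let $\alpha$ be the linear form with $\alpha(u)=\log\eps$ and $\alpha(u^*)=\log\beta$. Then, for $v$ on the chosen side of $u$,
\begin{equation}\label{eq:tangent}
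N(v)-\alpha(v)=\sum_{\mu\in\PP\cap(u,v)}\kappa(\mu)\,|[\mu,v]|.
\end{equation}
\end{prop}
\begin{proof}
The function $\varphi_\nu(v)=[\nu^-,v]_+-[\nu,v]_++[\nu^+,v]_+$ vanishes outside $I(\nu)$, and equals $\min(a,b)$ at $a\nu^-+b\nu^+\in I(\nu)$. Subtracting $\delta(\nu)\varphi_\nu$ turns the linear interpolation of $N$ on $I(\nu)$ into its interpolations on $(\nu^-,\nu)$ and $(\nu,\nu^+)$. Hence $N+\sum_\nu\delta(\nu)\varphi_\nu$ is linear on $\PP$. Since $\sum\delta(\nu)|\nu|^2$ converges, we may rearrange the terms. We get \eqref{eq:formula} with some coefficients $c(\mu)$ in place of $\kappa(\mu)$, such that $\sum|c(\mu)||\mu|^2$ converges.

It follows that \eqref{eq:tangent} holds with the coefficients $c(\mu)$, for some linear form $\alpha$ with $\alpha(u)=N(u)$. If $v=u^*+ku$, every node $\mu\in(u,v)$ has $|\mu|>|v|$, so the right-hand side tends to $0$ as $k\to\infty$. By \eqref{eq:beta}, we get $\alpha(u^*)=\log\beta$.

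Let now $u$ be a node, and let $\alpha_\pm,\beta_\pm$ correspond to its two sides. Then $\alpha_+-\alpha_-=c(u)[u,\cdot\,]$. Evaluating at $u^+=u-u^-$ gives $c(u)=\log(\beta_+\beta_-/\eps)$. When the recurrence for $t(u^\pm+ku)$ is continued to $k=-1$, it takes the value $t(u^\mp)$. Thus $\beta_-=\bar\beta_+\eps$, and $c(u)=\kappa(u)$ by \eqref{eq:beta}.
\end{proof}

We use \eqref{eq:formula} to extend $N$ to the whole quadrant. The extension is positively homogeneous, and it is strictly convex on every line which avoids the origin.

\section{Collisions}\label{section:collisions}

\subsection{Definitions}
From now on, $L$ is a sufficiently large real number, and
$$\Lambda=\log L,\qquad T=\Lambda^5.$$

\begin{defi}
A \emph{collision} is a pair $(v,w)$ of distinct elements of $\PP$ such that $N(v)=N(w)\leq L$.
\end{defi}

We write $A\ll B$ for $A=O(B)$, and $A\lesssim B$ for $|A|\leq L^{O(1)}B$. A real number $A$ is \emph{small} if $A\lesssim e^{-T}$. A rational number is \emph{short} if its numerator and denominator are $\lesssim 1$. Thus a number which is both short and small is zero. In each statement, the implied constants depend only on those in the hypotheses, so that in the end they are all absolute.

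By \eqref{eq:tail} and \eqref{eq:formula}, on the closure of an interval of depth at least $T$, the function $N$ differs from a linear form by a small quantity at all vectors $v$ with $|v|\lesssim1$. The $O(T^2)$ elements $u\in\PP$ with $N(u)<T$ cut the quadrant into such intervals. Their closures are called \emph{sectors}.

\subsection{The defect}
For $v_1,v_2,v_3\in\PP$ with $v_2\in(v_1,v_3)$, the \emph{defect}
$$\delta(v_1,v_2,v_3)=|[v_2,v_3]|\,N(v_1)+|[v_1,v_2]|\,N(v_3)-|[v_1,v_3]|\,N(v_2)$$
would vanish if $N$ were linear. By \eqref{eq:formula},
\begin{equation}\label{eq:defect}
\delta(v_1,v_2,v_3)=\sum_{\mu\in\PP\cap(v_1,v_3)}\kappa(\mu)G(\mu),
\end{equation}
where $G(\mu)=|[v_1,v_2][\mu,v_3]|$ if $\mu\in(v_2,v_3)$, and $G(\mu)=|[v_1,\mu][v_2,v_3]|$ otherwise. Each $G(\mu)$ is a positive integer. Thus, if all $|v_i|$ are $O(L)$, then \eqref{eq:kappa} and \eqref{eq:tail} give
\begin{equation}\label{eq:depth}
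\log\delta(v_1,v_2,v_3)=-2d(v_1,v_3)+O(\Lambda).
\end{equation}

\begin{lem}\label{lem:multiplicity}
A given element of $\PP$ occurs in $O(T^2)$ collisions.
\end{lem}
\begin{proof}
Suppose that three elements of $\PP$ in one sector have the same norm $n\leq L$. Their defect is an integer multiple of $n$. It is also positive and small, which is impossible.
\end{proof}

\subsection{Diophantine background}
Let $h$ denote the absolute logarithmic Weil height. We use the following two results, for positive real numbers in a number field of degree at most $4$.

\begin{theorem}[Liouville, see \cite{Waldschmidt}]
If $\gamma\neq1$, then $|\gamma-1|\geq\exp(-O(1+h(\gamma)))$.
\end{theorem}

\begin{theorem}[Baker, in the form of \cite{BW}]
Let $n\leq4$, let $H\geq1$ and let $B\geq3$. If $h(\gamma_i)\leq H$ and if the $c_i$ are integers with $|c_i|\leq B$, then $|c_1\log\gamma_1+\dots+c_n\log\gamma_n|$ is zero or at least $\exp(-O(H^n\log B))$.
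\end{theorem}

In particular, a small linear form in the logarithms of three short positive rational numbers, with short integer coefficients, is zero. This is the reason for our choice of $T$.

\section{Ladders}\label{section:ladders}

We first treat families of collisions which run through many different depths on both sides.

\begin{defi}
A \emph{ladder} of length $n$ is a sequence of collisions $(v_j,w_j)$, $0\leq j\leq n$, with the following properties. The sequences $(v_j)$ and $(w_j)$ are strictly monotone. The intervals $(v_0,v_j)$, $1\leq j\leq n$, have distinct apexes, and so do the intervals $(w_0,w_j)$.
\end{defi}

\begin{prop}\label{prop:ladder}
Every ladder has length at most $\Lambda^{12}$.
\end{prop}

For the rest of this section, we assume that a longer ladder is given. Primed symbols always denote, for the $w_j$, the analogues of the symbols defined for the $v_j$.

\subsection{Proof of Proposition \ref{prop:ladder} - first step : Reduction to two chains}
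Let $\nu_j$ be the apex of $(v_0,v_j)$, and let $u_j$ be its parent on the side of $v_0$. The intervals $(v_0,v_j)$ increase, so $I(\nu_j)\subset(u_{j+1},\nu_{j+1})$. Hence either $u_j=u_{j+1}$ or $|u_j|\geq2|u_{j+1}|$. The $u_j$ thus take $O(\Lambda)$ values, and so do the $u'_j$.

We keep $\gg\Lambda^{10}$ of the collisions, for which $u_j=u$ and $u'_j=u'$ are constant, and we number them in the reverse order. In the notation of Section \ref{ssection:chains}, we have $\nu_j=u^*+k_ju$, and both $k_j$ and $k'_j$ are positive and strictly increasing. Moreover,
$$v_j=p_j(\nu_j-u)+q_j\nu_j=b_j\nu_j-p_ju,$$
where $p_j\geq1$ and $q_j\geq0$ are coprime and $b_j=p_j+q_j$. We set
$$X_j=\beta\eps^{k_j}=e^{\alpha(\nu_j)},\qquad \Gamma_j=\frac{p_j+q_j\eps^{-2}}{(1-\eps^{-2})^2},\qquad F_j=N(v_j)-\alpha(v_j).$$
By \eqref{eq:tangent}, $\log X_j=N(\nu_j)+O(1)$ and $X_j^{-2}\ll F_j\lesssim X_j^{-2}$. More precisely, we claim that
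\begin{equation}\label{eq:excess}
F_j=4\Gamma_jX_j^{-2}(1+\eta_j)\quad\textrm{with }\eta_j\lesssim\eps^2X_j^{-2}.
\end{equation}
Indeed, drop the index $j$. The nodes $\mu=\nu+iu$, $i\geq0$, lie in $(u,v)$. They satisfy $|[\mu,v]|=p+ib$ and $\kappa(\mu)=4X^{-2}\eps^{-2i}(1+O(X^{-2}))$, by \eqref{eq:kappa} and \eqref{eq:beta}. Since $\sum_i(p+ib)\eps^{-2i}=\Gamma$, they give the main term in \eqref{eq:tangent}. Every other node in $(u,v)$ lies between two consecutive elements $\nu+(i-1)u$ and $\nu+iu$, with $i\geq0$. Its norm is therefore at least $2N(\nu)-N(u)-1$, and \eqref{eq:excess} follows from \eqref{eq:tail}.

Consider the linear form $\ell(v,w)=\alpha(v)-\alpha'(w)$ on $\R^4$, and set
$$y_j=\min(\log X_j,\log X_j'),\qquad H=\max(N(u),N(u'))+\Lambda.$$
Since $(v_j,w_j)$ is a collision, we have
\begin{equation}\label{eq:ell}
\ell(v_j,w_j)=F_j'-F_j\lesssim e^{-2y_j}.
\end{equation}

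\subsection{Proof of Proposition \ref{prop:ladder} - second step : An exact relation}
Let $A$ be a large constant. We keep only every $\lceil 3A\Lambda\rceil$-th collision. Then the first term and all the increments of the sequence $\log X_j$ are at least $A(N(u)+\Lambda)$, and similarly for $\log X'_j$.

The spaces spanned by the $(v_i,w_i)$ with $i\geq j$ decrease with $j$, so they are constant on a run containing a quarter of the indices. We number this run $1,\ldots,n$. Then $n\gg_A\Lambda^9$ and $y_{n-2}\gg_A\Lambda^{10}$. By Cramer's rule, each $(v_j,w_j)$ in the run is a combination, with short coefficients, of at most four collisions of index at least $n$. Hence $F_j-F'_j\lesssim e^{-2y_n}$ by \eqref{eq:ell}.

For $j<n$, it follows that $F_j/F'_j-1\lesssim e^{-2(y_n-y_j)}$. If $A$ is large, this shows that $\log X_j$ and $\log X_j'$ are both $y_j+O(\Lambda)$, with a constant independent of $A$. Therefore, for $j\leq n-2$, both $y_j$ and $y_{j+1}-y_j$ are at least $AH/2$. By \eqref{eq:excess}, the number $\rho_j=\Gamma_jX_j^{-2}/(\Gamma_j'X_j'^{-2})$ then satisfies
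\begin{equation}\label{eq:rho}
|\rho_j-1|\leq\exp\left(-\min(y_j,\,y_n-y_j)\right)\qquad(j\leq n-2).
\end{equation}
Note that $\eps$, $\beta$, $\Gamma_j$ and their primed analogues have height $O(H)$.

\begin{lem}
We have $\Q(\eps)=\Q(\eps')$ and $\rho_{n-2}=1$.
\end{lem}
\begin{proof}
There is an index $j\leq n-3$ such that $g=y_{j+1}-y_j$ satisfies
$$Ag\leq\min(y_j,\,y_n-y_{j+1}).$$
Otherwise each step would multiply $y_j$, or divide $y_n-y_j$, by at least $1+1/A$, and since $y_n\ll L$ we would have $n\ll_A\Lambda$. Now $\rho_j/\rho_{j+1}=R/R'$, where
$$R=\eps^{2(k_{j+1}-k_j)}\,\frac{p_j+q_j\eps^{-2}}{p_{j+1}+q_{j+1}\eps^{-2}}.$$
The number $R/R'$ has height $O(g)$, and it is $1+O(e^{-Ag})$ by \eqref{eq:rho}. For $A$ large, Liouville's inequality gives $R=R'$. On the other hand, $\log R\geq2g-O(H)>0$ and $\log\bar R\leq-2g+O(H)<0$. So $R$ is irrational, and the two fields coincide.

Take now $j=n-2$. Then $\rho_j$ is the product of a number of height $O(H)$ and of the unit $\theta=\eps'^{2k_j'}\eps^{-2k_j}$. As $\rho_j$ is close to $1$, we have $\log\theta=O(H)$. A positive unit of a real quadratic field has height $|\log\theta|/2$, so $h(\rho_j)=O(H)$. Since $|\rho_j-1|\leq e^{-AH/2}$, Liouville's inequality gives $\rho_j=1$.
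\end{proof}

\subsection{Proof of Proposition \ref{prop:ladder} - third step}
We fix $j=n-2$ and omit this index. We know that
\begin{equation}\label{eq:exact}
\Gamma X^{-2}=\Gamma'X'^{-2},\qquad|\ell(v,w)|\leq\exp(-c\Lambda^{10})
\end{equation}
for some constant $c>0$. The norm of $1-\eps^{-2}$ down to $\Q$ is $4-t^2$, and that of $X$ is $t^2/(t^2-4)$. Taking norms in \eqref{eq:exact} thus gives
\begin{equation}\label{eq:norms}
\frac{(p-q)^2+pq\,t^2}{t^4}=\frac{(p'-q')^2+p'q't'^2}{t'^4}.
\end{equation}

\begin{lem}
We have $t=t'$ and $\{p,q\}=\{p',q'\}$.
\end{lem}
\begin{proof}
Assume first that $N(u),N(u')\leq\Lambda^2$. The number $\ell(v,w)$ is a linear form in the logarithms of $\eps,\beta,\eps',\beta'$, with short integer coefficients. By Baker's theorem, it is zero or at least $\exp(-O(\Lambda^9))$ in absolute value. So it is zero by \eqref{eq:exact}. Exponentiating and taking norms, we obtain
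$$\left(\frac{t^2}{t^2-4}\right)^{b}=\left(\frac{t'^2}{t'^2-4}\right)^{b'}.$$
In lowest terms, the numerator and the denominator of $t^2/(t^2-4)$ differ by $1$ or $4$. Two $i$-th powers of positive integers, with $i\geq2$, never differ by $1$ or $4$, so this fraction is not a proper power. Hence $t=t'$ and $b=b'$. Since $(p-q)^2+pq\,t^2=b^2+pq(t^2-4)$, equation \eqref{eq:norms} gives $pq=p'q'$.

Assume now that $\max(N(u),N(u'))>\Lambda^2$. The left-hand side of \eqref{eq:norms} is at least $t^{-4}$ and is $\lesssim t^{-2}$. It follows that both $N(u)$ and $N(u')$ exceed $\Lambda^2/3$. This left-hand side equals $a\eps^{-i}(1+\eta)$ with $\eta\lesssim\eps^{-2}$, where $(a,i)=(pq,2)$ if $q\neq0$, and $(a,i)=(1,4)$ if $q=0$, in which case $p=1$. Thus $\gamma=(a/a')\eps'^{i'}\eps^{-i}$ is within $e^{-\Lambda^2/2}$ of $1$. The logarithm of its unit factor is $O(\Lambda)$, so $h(\gamma)=O(\Lambda)$, and $\gamma=1$ by Liouville's inequality. A positive rational unit equals $1$, whence $a=a'$ and $\eps^i=\eps'^{i'}$. If $i\neq i'$, then $t=t'^2-2$ or $t'=t^2-2$, which is impossible because $3$ divides $t$ and $t'$. So $i=i'$, $t=t'$ and $pq=p'q'$. Then \eqref{eq:norms} gives $b=b'$.
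\end{proof}

If $(p,q)=(p',q')$, then $X=X'$ by \eqref{eq:exact}. Taking traces gives $t(\nu)=t(\nu')$. By Lemma \ref{lem:pairs}, we have $u=u'$ and $\nu=\nu'$, so that $v=w$, a contradiction.

Otherwise $p'=q$ and $q'=p$, and these are distinct positive integers. Set $y=(p-q)/b$ and $N=N(u)$. By \eqref{eq:exact},
$$\frac{X^2}{X'^2}=\frac{p\eps+q\eps^{-1}}{q\eps+p\eps^{-1}}=\frac{1+y\tanh N}{1-y\tanh N}.$$
Since $\alpha(v)=b\log X-pN$, we get $\ell(v,w)=-b\,\psi(y)$, where
$$\psi(y)=yN-\artanh(y\tanh N).$$
The function $\psi$ is odd, concave on $[0,1]$, and zero at $0$ and $1$. The value $\psi(1/2)$ increases with $N$ and exceeds $0.08$ for $N=N(\e_1)$. As $1/b\leq|y|\leq1-1/b$, we obtain $|\ell(v,w)|\geq0.16$. This contradicts \eqref{eq:exact} and proves the proposition. \hfill\qed

\section{Collisions in a plane}\label{section:planes}

We now prove a weaker version of the main theorem, which will be used for the general case.

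\begin{theorem}\label{theorem:plane}
Let $S\in GL(2,\Q)$ have short entries. Then there are $O(\Lambda^{38})$ collisions of the form $(v,Sv)$.
\end{theorem}

Let $Z$ be the set of these $v$. We may assume that $Z\neq\emptyset$, so that $S$ is not the identity. The elements of $Z$ and of $SZ$ are nodes, because $m$ takes the values $1$ and $2$ only once. The map $S$ preserves or reverses the order. We set
$$\Delta=|\det S|,\qquad D(v)=N(v)-N(Sv).$$
If $v_1<v_2<v_3$ are elements of $\PP$ at which $D$ vanishes and whose images lie in $\PP$, then
\begin{equation}\label{eq:samedefect}
\delta(Sv_1,Sv_2,Sv_3)=\Delta\,\delta(v_1,v_2,v_3).
\end{equation}
For $v_1,v_2,v_3\in Z$, it follows from \eqref{eq:depth} that
\begin{equation}\label{eq:samedepth}
d(Sv_1,Sv_3)=d(v_1,v_3)+O(\Lambda).
\end{equation}

\subsection{Splitting nodes}
For a node $\nu$, the set $J(\nu)=\{v\in\PP\,|\,\nu^-<v\leq\nu^+\}$ is the disjoint union of two \emph{halves}, namely $J(\nu^-+\nu)$ and $J(\nu+\nu^+)$. We say that $\nu$ \emph{splits} a finite set $Y$ of nodes if both halves meet $Y$. The nodes which split $Y$ are the inner vertices of a binary tree with set of leaves $Y$. They correspond bijectively to the pairs of consecutive elements of $Y$.

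\begin{lem}\label{lem:nested}
A family of pairwise nested nodes which split $Z$ has $O(\Lambda^{13})$ elements. The same holds for $SZ$.
\end{lem}
\begin{proof}
Let $\mu_1,\ldots,\mu_n$ be such a family, each node lying below the previous one. Choose $z\in Z\cap J(\mu_n)$. For $i<n$, choose $z_i\in Z$ in the half of $J(\mu_i)$ which does not contain $z$. Discard the index $i$ with $\mu_i=z$, if there is one, and keep the indices for which $z_i$ lies on the more frequent side of $z$.

If $i<i'$ are two remaining indices, then $(z,z_i)$ is contained in $I(\mu_i)$ and contains both $z_{i'}$ and $\mu_{i'}$. Hence $N(\mu_i)\leq d(z,z_i)\leq N(\mu_{i'})$. Discard the last index and keep every $\lceil A\Lambda\rceil$-th of the others, for a large constant $A$. By Lemma \ref{lem:growth} c) and \eqref{eq:samedepth}, the depths $d(z,z_i)$ are then distinct, and so are the depths $d(Sz,Sz_i)$. We have found a ladder of length $\gg n/\Lambda-2$, and Proposition \ref{prop:ladder} applies. For $SZ$, replace $S$ by $S^{-1}$.
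\end{proof}

Call a node \emph{shallow} if one of its parents has norm less than $T$. The shallow nodes lie in $O(T^2)$ chains, and the nodes in a chain are pairwise nested. By Lemma \ref{lem:nested}, only $O(\Lambda^{23})$ shallow nodes split $Z$ or $SZ$. We cut $Z$ between the corresponding pairs of consecutive elements, and we let $Y$ be one of the $O(\Lambda^{23})$ pieces. It suffices to show that $|Y|\ll\Lambda^{15}$.

We may assume that $|Y|\geq3$. Let $U$ be the interval between the extreme elements of $Y$. The root of the tree of $Y$ is not shallow, and neither is any node below it. The same holds for $SY$. Therefore \emph{no node in $U$ or in $SU$ is shallow}, and both intervals have depth at least $T$.

Call a node $\nu$ \emph{rich} if each half of $J(\nu)$ contains at least three elements of $Y$. In the tree of $Y$, the vertices having at least three leaves below them form a subtree whose branch points are the rich nodes. If there are $r$ rich nodes, this subtree is a union of $r+1$ descending paths. So $|Y|\ll(r+1)\Lambda^{13}$ by Lemma \ref{lem:nested}. It remains to prove that $r\ll\Lambda^2$.

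\subsection{Rich nodes}
For a rich node $\nu$, let $U(\nu)\subset U$ be the interval between the extreme elements of $Y\cap I(\nu)$. Its apex is $\nu$. Let $\nu'$ be the apex of $SU(\nu)$.

\begin{lem}\label{lem:rich}
We have $S\nu=\lambda\nu'$ for a short positive rational number $\lambda=\lambda(\nu)$. Moreover, $N(\nu)-\lambda N(\nu')\lesssim e^{-2N(\nu)}$, and
\begin{equation}\label{eq:rich}
2\left(1-\lambda^{-1}\right)N(\nu)-\log(\lambda/\Delta)\quad\textrm{is small.}
\end{equation}
\end{lem}
\begin{proof}
Write $U(\nu)=(v_1,v_4)$, and choose $v_2,v_3\in Y$ with $v_1<v_2<\nu<v_3<v_4$. Set $\mu=S^{-1}\nu'$. By \eqref{eq:samedepth}, we have $N(\nu')=N(\nu)+O(\Lambda)$. By Lemma \ref{lem:growth} c), every node of $U(\nu)$ other than $\nu$ has norm at least $N(\nu)+T-1$, and similarly for $\nu'$.

If $\mu\geq v_3$, then $d(Sv_1,Sv_3)\geq N(\nu')+T-1$, while $d(v_1,v_3)=N(\nu)$. This contradicts \eqref{eq:samedepth}. So $\mu<v_3$, and similarly $\mu>v_2$.

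Set $\eta=\kappa(\nu)e^{-T}$. By \eqref{eq:formula} and \eqref{eq:tail}, there is a linear form $\ell$ such that, for all $v$ in the closure of $U(\nu)$ with $|v|\lesssim 1$,
$$D(v)-\ell(v)-\kappa(\nu)[\nu,v]_++\Delta\kappa(\nu')[\mu,v]_+\lesssim\eta.$$
Since $D(v_1)=D(v_2)=0$, the coefficients of $\ell$ are $\lesssim\eta$. Since $D(v_3)=D(v_4)=0$, we then get $|\kappa(\nu)\nu-\Delta\kappa(\nu')\mu|\lesssim\eta$. So $[\nu,\mu]$ is small and short, hence zero. Write $\mu=\nu/\lambda$. Then $\kappa(\nu')/\kappa(\nu)-\lambda/\Delta$ is small, and so is $2N(\nu)-2N(\nu')-\log(\lambda/\Delta)$ by \eqref{eq:kappa}. Finally, $N(\nu)-\lambda N(\nu')=D(\nu)\lesssim\eta$. The last two estimates give \eqref{eq:rich}.
\end{proof}

Since $N(\nu)\geq T$, it follows from \eqref{eq:rich} that $\lambda=1+O(\Lambda/T)$. Note also that the common ancestor of two rich nodes which are not nested is rich.

\begin{lem}\label{lem:notone}
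If $\Delta\neq1$, then there are $O(\Lambda^2)$ rich nodes.
\end{lem}
\begin{proof}
To a rich node $\nu$, we attach $r(\nu)=\lambda/\Delta$ and $z(\nu)=2(1-\lambda^{-1})\nu$. By \eqref{eq:rich}, if one of $\lambda$ and $r(\nu)$ equals $1$, then so does the other. As $\Delta\neq1$, neither does. Again by \eqref{eq:rich}, we have $\log\lambda\ll|\log r(\nu)|/T$, whence
\begin{equation}\label{eq:r}
\log r(\nu)=-(1+O(1/T))\log\Delta.
\end{equation}

Suppose that $r(\nu_1)$ and $r(\nu_2)$ are multiplicatively dependent. Being short, they are powers of one rational number, with non-zero exponents of size $O(\Lambda)$. By \eqref{eq:r}, the exponents are equal. Then $\lambda(\nu_1)=\lambda(\nu_2)$, and $N(\nu_1)-N(\nu_2)$ is small by \eqref{eq:rich}. So $\nu_1$ and $\nu_2$ are not nested.

Let $\alpha$ be a linear form which approximates $N$ on $U$. By \eqref{eq:rich}, the number $\alpha(z(\nu))-\log r(\nu)$ is small. Any three distinct rich nodes satisfy a relation $\sum c_iz(\nu_i)=0$ with short integers $c_i$. All the $c_i$ are non-zero, because the $z(\nu_i)$ are pairwise non-parallel. Then $\sum c_i\log r(\nu_i)$ is small, hence zero by Baker's theorem. Therefore the numbers $r(\nu)$ generate a subgroup of $\Q_{>0}$ of rank at most $2$.

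These numbers are pairwise distinct. Indeed, if $r(\nu_1)=r(\nu_2)$ and $\nu_1\neq\nu_2$, then $\nu_1$ and $\nu_2$ are not nested. Let $\nu_0$ be their common ancestor. The relation above shows that $r(\nu_0)$ and $r(\nu_1)$ are multiplicatively dependent, although $\nu_0$ and $\nu_1$ are nested. This is impossible.

Finally, $\prod p^{n_p}\mapsto\sum|n_p|\log p$ is a norm on $\Q_{>0}\otimes\R$ which is at least $\log2$ on the non-trivial elements of $\Q_{>0}$. By a packing argument, a subgroup of rank at most $2$ has $O(\Lambda^2)$ elements of norm $O(\Lambda)$.
\end{proof}

\begin{lem}\label{lem:one}
If $\Delta=1$, then there is at most one rich node.
\end{lem}
\begin{proof}
Let $\nu$ be rich. By \eqref{eq:rich}, $\lambda-1$ is small, so $\lambda=1$. By Lemma \ref{lem:rich} and \eqref{eq:gap}, we get $S\nu=\nu'$ and $m(\nu)=m(\nu')$.

If there are two rich nodes, then there are two nested ones, say $\mu$ below $u$. As $U(\mu)\subset U(u)$, the node $\mu'=S\mu$ is below $u'=Su$. If $u$ and $\mu$ are neighbours, then so are $u'$ and $\mu'$. By Lemma \ref{lem:pairs}, $S$ is then the identity, a contradiction.

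Otherwise, $I(\mu)$ lies between two consecutive neighbours $\nu$ and $\nu-u$ of $u$. Likewise, $I(\mu')$ lies between two consecutive neighbours $\nu'$ and $\nu'-u'$ of $u'$. Write $U(\mu)=(v_1,v_2)$ with $v_1\in(u,v_2)$. Then $\nu$ is the apex of $(u,v_2)$ and lies in $(u,v_1)$. Since it is not shallow, \eqref{eq:defect} shows that
$$\delta(u,v_1,v_2)=\kappa(\nu)\,|[v_1,v_2]|\,(1+\eta)$$
with $\eta$ small. The same holds for $(u',Sv_1,Sv_2)$ and $\nu'$. By \eqref{eq:samedefect} and \eqref{eq:kappa}, the difference $N(\nu)-N(\nu')$ is small.

On $(u,v_2)$, the function $D$ is linear up to an error $\lesssim e^{-2N(\nu)}$, and it vanishes at both ends. Hence $D(\nu)\lesssim e^{-2N(\nu)}$. Next, $[u',S\nu]$ and $[u',\nu']$ have absolute value $1$ and the same sign, so $S\nu=\nu'+\theta u'$ with $\theta$ short. As $N$ is linear up to a small error on $SU$, the number $\theta N(u')$ differs from $N(S\nu)-N(\nu')$ by a small quantity. It is therefore small, and $\theta=0$.

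Thus $S\nu=\nu'$, and $m(\nu)=m(\nu')$ by \eqref{eq:gap}. Applying Lemma \ref{lem:pairs} to $u$ and $\nu$, we find again that $S$ is the identity.
\end{proof}

Lemmata \ref{lem:notone} and \ref{lem:one} complete the proof of Theorem \ref{theorem:plane}.

\section{The general case}\label{section:main}

\subsection{Collisions in a hyperplane}

\begin{prop}\label{prop:hyperplane}
Let $s$ and $s'$ be linear forms on $\R^2$ with short integer coefficients, not both zero. Then there are $O(\Lambda^{52})$ collisions $(v,w)$ with $s(v)=s'(w)$.
\end{prop}
\begin{proof}
If $s(v)=s'(w)=0$, then $v$ or $w$ is determined, and Lemma \ref{lem:multiplicity} applies. After changing signs if necessary, it is enough to count the collisions with $s(v)=s'(w)>0$.

Parametrise the line $s=1$ by one of the two standard coordinates, denoted by $\xi$. Let $f(\xi)$ be the restriction of $N$ to the part of this line in the quadrant. Define $\xi'$ and $f'$ similarly from $s'$ (primes do not denote derivatives). A collision is determined by the short parameters $\xi,\xi'$ of $v/s(v)$ and $w/s'(w)$, and these satisfy $f(\xi)=f'(\xi')$. Both functions are strictly convex. Dividing the collisions into four classes and changing the signs of the parameters, we may assume that both are increasing. We then list the collisions as $(v_j,w_j)$, $0\leq j\leq n$, with $\xi_j$ and $\xi'_j$ strictly increasing. Set
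$$\sigma_j=\frac{f(\xi_{j+1})-f(\xi_j)}{\xi_{j+1}-\xi_j}>0,\qquad a_j=-\tfrac12\log\sigma_j,$$
and define $\sigma'_j$ and $a'_j$ similarly. The quotient $\sigma_j/\sigma'_j=(\xi'_{j+1}-\xi'_j)/(\xi_{j+1}-\xi_j)$ is short, so $a'_j=a_j+O(\Lambda)$. The difference $\sigma_j-\sigma_{j-1}$ is a short positive multiple of $\delta(v_{j-1},v_j,v_{j+1})$. By \eqref{eq:depth}, for $1\leq j<n$,
\begin{align}
\log(\sigma_j-\sigma_{j-1})&=-2d(v_{j-1},v_{j+1})+O(\Lambda),\label{eq:one}\\
\log(\sigma_j-\sigma_0)&=-2d(v_0,v_{j+1})+O(\Lambda),\label{eq:all}
\end{align}
where \eqref{eq:all} is obtained by summation from \eqref{eq:one}. The same holds with primes.

Group the indices $j$ into \emph{windows} according to the value of $\lfloor a_j/\Lambda\rfloor$. Let $A$ be a large constant. If $a_j\leq a_0-A\Lambda$, then $\sigma_j\geq2\sigma_0$ and $\sigma'_j\geq2\sigma'_0$. By \eqref{eq:all}, both $d(v_0,v_{j+1})$ and $d(w_0,w_{j+1})$ are then $a_j+O(\Lambda)$. Choosing such an index in every $\lceil A\rceil$-th non-empty window, we obtain a ladder. By Proposition \ref{prop:ladder}, there are $O(\Lambda^{12})$ non-empty windows.

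Call $j$ a \emph{break} if $\sigma_j/\sigma'_j\neq\sigma_{j-1}/\sigma'_{j-1}$. These two quotients are short, so at a break one of $\sigma_j/\sigma_{j-1}$ and $\sigma'_j/\sigma'_{j-1}$ exceeds $1+L^{-O(1)}$. Consider the breaks of the first kind in a given window, and let $i$ be the last one. By \eqref{eq:one}, for each of them, the apex of $(v_{j-1},v_{j+1})$ has norm $a_i+O(\Lambda)$. It lies in $(v_0,v_{i+1})$, whose depth is at least $a_i-O(\Lambda)$ by \eqref{eq:all}. By Lemma \ref{lem:growth} d), there are $O(\Lambda^2)$ such nodes, and each arises from at most two indices. The breaks of the second kind are counted in the same way. So there are $O(\Lambda^{14})$ breaks in all.

Between two consecutive breaks, the points $(\xi_j,\xi'_j)$ lie on a line. The corresponding collisions thus lie in the subspace of $\R^4$ spanned by two of them. This subspace is the graph of a matrix in $GL(2,\Q)$ with short entries, and Theorem \ref{theorem:plane} applies.
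\end{proof}

\subsection{The main theorem}\label{ssection:main}

\begin{theorem}\label{theorem:main}
Let $E(x)$ be the number of pairs of distinct Markov triples having the same largest entry, this entry being at most $x$. Then, for $x\geq 16$,
$$E(x)=O\left((\log\log x)^{72}\right).$$
\end{theorem}
\begin{proof}
Take $L=\log 3x$, which we may assume to be large. Each pair counted by $E(x)$ gives a collision. Fix two sectors, and let $\alpha$ and $\alpha'$ be linear forms approximating $N$ on them. For each collision $(v,w)$ with $v$ in the first sector and $w$ in the second, the number $\alpha(v)-\alpha'(w)$ is small. If these collisions spanned $\R^4$, Cramer's rule would show that the coefficients of $\alpha$ are small. This is impossible, since $\alpha(v)\geq1/2$.

These collisions therefore lie in a hyperplane defined by short integers. By Proposition \ref{prop:hyperplane}, there are $O(\Lambda^{52})$ of them. The number of pairs of sectors is $O(T^4)=O(\Lambda^{20})$, and the theorem follows.
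\end{proof}

The implied constant is effective. We have made no attempt to optimise the exponent.

\section{Applications}\label{section:applications}

\subsection{Counting Markov numbers}
Zagier showed that there are $C(\log x)^2+O(\log x\,(\log\log x)^2)$ Markov triples with entries at most $x$ \cite{Zagier}. Every Markov number is the largest entry of some triple, and $E(x)$ is absorbed by the error term. We deduce the following.

\begin{corol}
The number of distinct Markov numbers up to $x$ is
$$C(\log x)^2+O\left(\log x\,(\log\log x)^2\right),$$
and all but $O((\log\log x)^{72})$ of them satisfy the uniqueness conjecture. \hfill\qed
\end{corol}

\subsection{Total Grassmannians of string modules}
Let $\mathcal A$ be the coefficient-free cluster algebra of the once-punctured torus. Its quiver is an oriented triangle with double arrows, and the group $\mathfrak S_3$ acts on its cluster variables by permuting the initial ones. Each non-initial cluster variable $z$ is the cluster character of a module $M_z$ over a Jacobian algebra \cite{DWZ}. It is the string module attached to the corresponding arc \cite{Labardini}. Thus $z(1,1,1)=\chi(\Gr(M_z))$ is given by the product in $SL(2,\Z)$ of \cite[\S 6.3]{ADSS}.

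\begin{corol}
All but $O((\log\log x)^{72})$ of the non-initial cluster variables $z$ of $\mathcal A$ with $\chi(\Gr(M_z))\leq x$ are determined by $\chi(\Gr(M_z))$, up to the action of $\mathfrak S_3$.
\end{corol}
\begin{proof}
Evaluation at $(1,1,1)$ identifies the clusters of $\mathcal A$ with the ordered Markov triples \cite{Propp,BBH}. It matches the $\mathfrak S_3$-orbits of non-initial cluster variables with the Markov triples other than $(1,1,1)$, in such a way that $z(1,1,1)$ is the largest entry. Now apply Theorem \ref{theorem:main}.
\end{proof}

\subsection{The simple length spectrum of the modular torus}
The isometry classes of simple closed geodesics on the modular torus correspond to the elements $v\in\PP$. The class of $v$ has length $2N(v)$, and it consists of six unoriented geodesics if $v$ is a node, see \cite{Cohn,MR}.

\begin{corol}
Among the lengths at most $L$ of simple closed geodesics on the modular torus, all but $O((\log L)^{72})$ have multiplicity exactly six. \hfill\qed
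\end{corol}

\section{Examples}

\subsection{The first defect}
We have $m(1,1)=5$ and
$$N(\e_1)+N(\e_2)-N(1,1)=0.021595\ldots$$
By \eqref{eq:defect}, this number equals $\sum\min(a,b)\,\kappa(a,b)$, the sum being taken over all nodes $(a,b)$. The nodes $(1,1)$, $(2,1)$, $(1,2)$, $(3,1)$ and $(4,1)$ have Markov numbers $5$, $13$, $29$, $34$ and $89$. They contribute approximately
$$0.017938+0.002633+0.000529+0.000385+0.000056=0.021541.$$
Here the parents are small. For a node which is not shallow, the apex alone gives the defect up to a small relative error, as in the proof of Lemma \ref{lem:one}.

\subsection{Kronecker strings}
Take $u=\e_1$. Its chain consists of the vectors $(k,1)$, and $m(k,1)=2,5,13,34,\ldots$ is the Fibonacci number $F_{2k+3}$. In \eqref{eq:beta}, we have $\eps=(3+\sqrt5)/2$ and $\beta=3+6/\sqrt5$, so that $\beta\bar\beta=9/5$. The corresponding string modules are the preprojective modules $M^k$ of dimension vector $(k,k+1)$ over a Kronecker subquiver, and the matrix formula reads
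$$\chi(\Gr(M^k))=\left[\begin{array}{cc}1&1\end{array}\right]\left[\begin{array}{cc}2&1\\1&1\end{array}\right]^k\left[\begin{array}{c}1\\1\end{array}\right].$$
Bugeaud, Reutenauer and Siksek used linear forms in logarithms to compare this chain with the chain of $\e_2$, which consists of Pell numbers \cite{BRS}. Theorem \ref{theorem:main} compares it with the whole tree at once. It shows that $F_{2k+3}$ satisfies the uniqueness conjecture for all but $O((\log n)^{72})$ values of $k\leq n$.

\end{document}
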